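\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\Ad}{\mathbf A_K}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\N}{\mathfrak N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bn}{\mathbf n}
\newcommand{\dd}{\mathrm d}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}

\title{Integral Points on Weak del Pezzo Pairs over Number Fields}
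\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of Manin's conjecture for $S$-integral points, with the predicted constant, for every split weak del Pezzo surface $X$ over a number field and every boundary $D\ne0$ such that $-K_X-D$ is nef of degree at least two and $X\setminus D$ has no nonconstant units. From degree three on, $X$ need not be split. For split pairs of degree one we prove the predicted lower bound. We also show that the predicted upper bound fails, on every Zariski open subset of a quartic del Pezzo surface minus a line, whenever there are infinitely many $S$-units.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Manin's conjecture \cite{FMT} on rational points of bounded height has a counterpart for integral points. It originates in the volume asymptotics of Chambert-Loir and Tschinkel \cite{CLT10} and was made precise by Wilsch \cite{Wil} and Santens \cite{San}. A group action gives access to whole classes of varieties, such as partial compactifications of vector groups \cite{CLT12} and toric varieties \cite{San}.

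Most del Pezzo surfaces have no such action. Derenthal and Wilsch \cite{DW} classified their possible boundaries in low degree and counted integral points on a quartic surface of type $\mathbf A_1+\mathbf A_3$ over $\mathbb Q$. Ortmann \cite{Ort} began the passage to number fields with a quartic surface of type $\mathbf A_3$ over imaginary quadratic fields. Over arbitrary number fields, Bernert and Derenthal treated the split smooth quintic surface minus a line \cite{BD} (see \cite{BDW} for equidistribution), and Bernert, Derenthal, Ortmann and Wilsch treated the surface of type $\mathbf A_1+\mathbf A_3$ minus a line \cite{BDOW}. Each of these papers deals with one surface, through the equations of its universal torsor.

Here we work with a general surface and a general boundary. The deciding invariant turns out to be the self-intersection of the log-anticanonical class. For split surfaces, the expected formula holds whenever this number is at least two. When it is one, the formula can be false over every number field other than $\mathbb Q$ and the imaginary quadratic fields.

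\subsection{The counting problem}
Let $K$ be a number field and $S$ a finite set of places containing the archimedean ones. Let $X$ be a weak del Pezzo surface over $K$ with $X(K)\neq\emptyset$. Let $D\ne0$ be a reduced divisor with strict normal crossings and geometrically irreducible components $D_i$, $i\in I$, such that
\[M=-K_X-D\]
is big and nef. Put $U=X\setminus D$. We assume that $\overline K[U]^\times=\overline K^\times$ and that $\Pic U_{\overline K}$ is torsion-free. We then call $(X,D)$ a \emph{pair} and $M^2$ its \emph{log degree}. In log degree at least two, the last two assumptions exclude only $U=\mathbb A^1\times\mathbb G_m$. The pair is \emph{split} if $\Pic X=\Pic X_{\overline K}$.

Let $\UU$ be a separated flat $\OO_S$-model of $U$ of finite type with $\UU(\OO_v)\neq\emptyset$ for all $v\notin S$. Let $H$ be the height defined by any adelic metric on $M$, and let $V$ be the complement in $U$ of the negative curves of $X_{\overline K}$. We study
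\[N(B)=\#\{P\in\UU(\OO_S)\cap V(K): H(P)\le B\}.\]

\begin{theorem}\label{main}
Let $(X,D)$ be a pair with $M^2\ge2$. If $M^2=2$, assume that the pair is split, or that the quadric onto which $|M|$ maps $X$ is isomorphic to $\PP^1_K\times\PP^1_K$. Then, as $B\to\infty$,
\begin{equation}\label{formula}
N(B)=cB(\log B)^{b-1}(1+o(1)),
\end{equation}
where $b$ and $c$ are the expected constants \eqref{constants}, and $c>0$.
\end{theorem}

If $D$ is the exceptional divisor over a singularity of type $\mathbf A$, then $M^2=K_X^2-2$. So the theorem covers every split quartic del Pezzo surface minus a singular point of type $\mathbf A$, including all surfaces of type $\mathbf A_1$, over every number field. It follows from a criterion (Theorem~\ref{criterion}) that also applies to some pairs of log degree one. The criterion recovers the main terms of \cite{DW,Ort,BD,BDOW} in all cases where $M$ is nef, and extends them to all $K$, $S$, models and metrics. Unlike those papers, we give no explicit error term.

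\begin{theorem}\label{lower}
For every split pair, $N(B)\gg B(\log B)^{b-1}$ as $B\to\infty$.
\end{theorem}

This includes the split smooth quartic surfaces minus a line and the split cubic surfaces minus a singular point of type $\mathbf A$. We do not prove asymptotic formulas for these. In fact, Theorem~\ref{main} does not extend to all pairs of log degree one. Consider
\begin{equation}\label{quartic}
x_0x_2-x_1x_3=x_0x_4-(x_3-x_2)(x_2-x_1)=0
\end{equation}
in $\PP^4$. This is a split quartic del Pezzo surface of type $\mathbf A_2$. Removing the line $x_0=x_1=x_2=0$ gives a pair of log degree one. We use the model defined by the same equations and the Weil height $H$ of $(x_0:x_1:x_2)$, which is log-anticanonical.

\begin{theorem}\label{counter}
Suppose that $\#S\ge2$. There is $\delta>0$ such that, for every dense open subset $V'$ of the surface \eqref{quartic} and all sufficiently large $B$,
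\[\#\{P\in\UU(\OO_S)\cap V'(K):H(P)\le B\}\ge B\exp\bigl((\log B)^{\delta/\log\log\log B}\bigr).\]
The right-hand side grows faster than $B(\log B)^a$ for every $a$.
\end{theorem}

The excess points that we construct lie in a Zariski dense thin set. Thus Theorem~\ref{counter} disproves the prediction in which a closed subset is removed. It does not contradict the version in \cite{San}, which allows the removal of a thin set.

\subsection{The expected asymptotic formula}\label{expected}
We follow \cite{CLT10}, \cite[\S2.5]{Wil} and \cite{San}; compare \cite[\S1.2]{BDOW}. A \emph{maximal face} is a pair of intersecting components of $D$, or $D$ itself if it is irreducible. Let $A=(A_v)_{v\in S}$ run through the tuples of maximal faces. In $\mathbb E=\Hom(\Pic X,\RR)\times\RR^{I\times S}$, put
\begin{align*}
V_A&=\Bigl\{(\beta,y): y_{i,v}=0\text{ for }i\notin A_v,\quad \beta\cdot D_i=\sum_{v\in S}y_{i,v}\text{ for }i\in I\Bigr\},\\
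C_A&=\{(\beta,y)\in V_A: y\ge0,\quad \beta\cdot E\ge0\text{ for every effective divisor }E\}.
\end{align*}
The integral points of $V_A$ normalise its Lebesgue measure. Dividing by $\dd(\beta\cdot M)$ gives a measure on the hyperplane $V_A^1=\{\beta\cdot M=1\}$. Since $M$ is big, $C_A\cap V_A^1$ is a compact polytope. Its volume is denoted by $\alpha_A$.

The metric gives measures $\tau_v=|\omega|_v/\|\omega\|_v$ on $U(K_v)$, where $\omega$ is a local $2$-form, viewed as a section of $\omega_X(D)$. By adjunction it also gives a measure on the $K_v$-points of $D_{A_v}=\bigcap_{i\in A_v}D_i$. Let $\tau_{A_v}$ be its total mass multiplied by $c_v^{\#A_v}$, where $c_v$ is $2$, $2\pi$ or $(1-q_v^{-1})/\log q_v$ for real, complex or finite $v$. Let $\rho$ be the rank of $\Pic U$, and let $L_S=\prod_{v\notin S}L_v$ be the partial Artin $L$-function of $\Pic U_{\overline K}$. Put
\[\tau_A=\prod_{v\in S}\tau_{A_v},\qquad
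\tau_\fin=\frac{\lim_{s\to1}(s-1)^\rho L_S(s)}{|\disc K|}\prod_{v\notin S}\frac{\tau_v(\UU(\OO_v))}{L_v(1)}.\]
The expected constants are
\begin{equation}\label{constants}
b=\rho+\sum_{v\in S}\#A_v=\dim V_A,\qquad c=\tau_\fin\sum_A\alpha_A\tau_A.
\end{equation}

\subsection{Strategy of the paper}
In Section~\ref{rulings}, we replace the universal torsor by a fibration of $U$ into affine lines. This gives birational coordinates $(u,z)$ and two divisors $\Theta$ and $\Xi$, whose heights measure the lengths of the sums over $u$ and over $z$. In log degree at least two, the inequality $C^2\ge-2$ for curves on $X$ allows us to choose the coordinates so that both sums are long.

In Section~\ref{sums}, we fix the heights with respect to all divisors at once, in the spirit of Peyre \cite{Pey}, and compare the number of points with an adelic volume. In Section~\ref{constant}, we compute this volume along the lines of \cite{CLT10}. The expected constant appears without any case distinction. Section~\ref{one} deals with log degree one.

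Counting along a fibration is a familiar approach to rational points; see for example \cite{FLS}. Our choice of coordinates is a geometric form of Dirichlet's passage to the complementary divisor. The treatment of skew lattices in Proposition~\ref{countvol} adapts an idea of Daniel \cite{Dan}. The use of o-minimal structures in this subject goes back to Frei and Pieropan \cite{FP}.

\subsection{Notation}
Let $d=[K:\mathbb Q]$, let $\N$ be the ideal norm, and let $q_v$ be the size of the residue field at $v$. Absolute values $|\cdot|_v$ are normalised as modules, and radii of balls refer to them. We use the Lebesgue measure on $\RR$, twice the Lebesgue measure on $\mathbb C$, and $\vol\OO_v=1$. On the adeles $\Ad$, the product measure is multiplied by $|\disc K|^{-1/2}$, so that $\vol(\Ad/K)=1$. We write $K_\infty=K\otimes\RR$ and $L=\log B$. Implied constants may depend on $K$, $S$, the pair, the model and the metric.

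\section{Passage to a ruling}\label{rulings}

\subsection{Rulings and their fibres}
As $-D=K_X+M$, the Kawamata--Viehweg theorem gives $H^j(X,\OO(-D))=0$ for $j=1,2$. Hence $D$ is a connected tree of smooth curves of genus zero. A component with $j$ neighbours has $M$-degree $2-j$. Therefore $D$ is a chain and $M\cdot D=2$.

A \emph{ruling} is a $K$-morphism $X\to\PP^1$ with generic fibre $\PP^1$ whose fibre class $F$ satisfies $D\cdot F=1$, or equivalently $M\cdot F=1$. One component $\sigma$ of $D$ is a section and the others are vertical. A \emph{boundary fibre} is a fibre containing a component of $D$. Their number $k$ is at most two, because $D$ is a chain. A fibre is \emph{special} if it is a boundary fibre or is geometrically reducible.

\begin{lemma}\label{fibres}
A reducible geometric fibre of a ruling has one of the following forms.
\begin{enumerate}
\item[(a)] A reduced chain with $(-1)$-curves at the ends and $(-2)$-curves in between.
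\item[(b)] $C+2\Gamma+C'$, obtained by blowing up the node of a fibre $C+C'$.
\item[(c)] $C+2\Gamma+C'+2\Gamma^*$, obtained from \textup{(b)} by blowing up a point of $\Gamma\setminus(C\cup C')$. Here $C,\Gamma,C'\subset D$ and $\Gamma^*\not\subset D$.
\end{enumerate}
A reducible non-boundary fibre has type \textup{(a)}, and $\sigma$ meets one of its ends. In particular, its components are defined over the field of definition of the fibre.
\end{lemma}

\begin{proof}
The fibre arises from a smooth one by blow-ups, none of which is centred on a $(-2)$-curve. This produces (a), or else (b) followed by successive blow-ups of points that lie only on the last exceptional curve.

A $(-2)$-curve $E\not\subset D$ satisfies $0\le M\cdot E=-D\cdot E$, so it is disjoint from $D$. In a nonreduced fibre, $\sigma$ meets one of the $(-2)$-curves $C,C'$, say $C$. Thus $C\subset D$. After one further blow-up, $\Gamma$ and $C'$ lie in $D$ as well. As $D$ is a chain, $\Gamma^*$ does not. Hence $\Gamma^*$ is not a $(-2)$-curve, and there is no other blow-up. The same remark on $(-2)$-curves proves the last assertions.
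\end{proof}

We call fibres of type (c) \emph{twisted}. From now on we require of a ruling with $k=2$ that one boundary fibre has a geometrically irreducible component of multiplicity one that is not in $D$. This is automatic for split pairs. Indeed, otherwise a coordinate $u$ on $\PP^1$ with its zero and pole at the boundary fibres has even divisor on $U$. Our assumptions on $U$ would then make $u$ a square in $\overline K(X)$, which it is not.

Let $m$ be the number of twisted fibres. Let $n$ be the sum, over the geometric non-boundary fibres, of the number of components minus one. We call the ruling \emph{admissible} if
\begin{equation}\label{admissible}
n+m+2k\le4.
\end{equation}
We attach to every ruling the class
\begin{equation}\label{Xi}
\Xi=M-(2-k)F-{\textstyle\sum'} E,
\end{equation}
where the sum is over the components of boundary fibres that are not in $D$.

\begin{theorem}\label{criterion}
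Suppose that a pair has admissible rulings whose classes $\Xi_1,\dots,\Xi_l$ $(l\ge1)$ have an effective sum, possibly zero. Then \eqref{formula} holds and $c>0$.
\end{theorem}

We prove this in Section~\ref{constant}. First we check that it gives the main result.

\begin{proof}[Deduction of Theorem~\ref{main}]
Riemann--Roch and vanishing give $h^0(M)=M^2+2$. A nef class of anticanonical degree at least two on $X$ is base point free \cite[Theorem~III.1]{Har}, and $-K_X\cdot M=M^2+2$. So $|M|$ maps $X$ birationally onto a surface of minimal degree. Over $\overline K$, this is a plane ($M^2=1$), a Veronese surface, or a scroll $S(a_0,a_1)$ with $0\le a_0\le a_1$ and $a_0+a_1=M^2$; see \cite{EH}.

Let $X_0$ be its minimal resolution and $D_0$ the push-forward of $D$. Then $K_X+D$ is the pull-back of $K_{X_0}+D_0$. Hence each blow-up in $X\to X_0$ is centred on the image of $D$, and its exceptional curve belongs to $D$ exactly when the centre is a node of that image.

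In the Veronese case, $X_0=\PP^2_K$ and $D_0$ is a line. Its successive strict transforms are fixed pointwise by the translations of $\PP^2\setminus D_0$. Thus $U$ is a partial equivariant compactification of $V=\mathbb G_a^2$, for which \eqref{formula} is the theorem of Chambert-Loir and Tschinkel \cite{CLT12}.

In the scroll case, let $F$ be the class of a pencil of lines. Then $D_0$ consists of a section $\sigma_0$ and $k$ fibres, and
\[M^2=K_{X_0}^2+2D_0\cdot(K_{X_0}+D_0)-D_0^2=4-\sigma_0^2-2k.\]
The $n$ blow-ups in non-boundary fibres are centred on the section. A twisted fibre contains three components of $D$, so it also requires a blow-up on the section. Therefore $-2\le\sigma^2\le\sigma_0^2-n-m$, that is,
\[n+m+2k\le6-M^2\le4.\]

If $M^2\ge3$, the pencil is unique, hence defined over $K$, and $k\le1$. For a smooth quadric we also have $k\le1$. Under our hypotheses, every pencil of lines is therefore an admissible ruling. By \eqref{Xi}, the class $\Xi-(M-2F)$ is effective. If $a_1\ge2$, so is $M-2F$. Otherwise the scroll is a smooth quadric, $M=F_1+F_2$, and $\Xi_1+\Xi_2$ is effective.
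\end{proof}

\subsection{Coordinates}\label{coordinates}
Fix a ruling, not necessarily admissible. Choose a coordinate $u$ on $\PP^1$ such that the fibre $X_\infty$ is smooth if $k=0$ and is a boundary fibre if $k\ge1$. For every closed point $t\ne\infty$, choose a component $G_t\not\subset D$ of $X_t$ that has multiplicity one and is geometrically irreducible over $K(t)$. By Lemma~\ref{fibres} and our requirement on rulings, this is possible for a suitable $u$. A twisted fibre is then necessarily $X_\infty$.

Contract all components over $\mathbb A^1$ other than the $G_t$. The result is $\mathbb A^1\times\PP^1$, with coordinates $(u,z)$ and $\sigma=\{z=\infty\}$. Let $\Delta$ be the reduced union of $\sigma$, $X_\infty$ and the contracted curves. Then $X\setminus\Delta$ is the complement of a finite set in $\mathbb A^2$. Write
\[\Delta=\sum_{i\in I}D_i+\sum_{j\in J}E_j\]
with $K$-irreducible components. These form a basis of $\Pic X$. So $\#J=\rho$, and the numbers $x_j=\beta\cdot E_j$ and $y_{i,v}$ ($i\in A_v$) are coordinates on $V_A$ that are compatible with its lattice. If $K_j$ is the field of definition of a geometric component of $E_j$, the $L$-function of $\Pic U_{\overline K}$ is $\prod_j\zeta_{K_j}$.

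Define divisors supported on $\Delta$ by
\[\Theta_0=X_\infty-\sum_{t\neq\infty}(X_t-G_t),\qquad -\operatorname{div}(\dd u\wedge\dd z)=\Delta+\Theta_0+\Xi.\]
Then
\begin{equation}\label{Mdec}
M\sim\Theta_0+\Xi+\sum_{j\in J}E_j.
\end{equation}
Since non-boundary fibres are reduced, $\Xi$ has the class \eqref{Xi}. We also put
\[\Theta=\begin{cases}\Theta_0+X_\infty&\text{if }k=0,\\ \Theta_0-\Gamma^*&\text{if $X_\infty$ is twisted,}\\ \Theta_0&\text{otherwise.}\end{cases}\]

We need charts near the fibre over a geometric point $t$. Put $w=u-t$, or $w=1/u$ if $t=\infty$. Suppose first that the fibre is reduced. Contracting it onto a component $C$ gives a fibre coordinate $z_C$ with its pole along $\sigma$. The resulting $\PP^1$-bundles differ by elementary transformations, so we may take
\[z_C=w^{\nu}(z-h(u)),\qquad \nu\in\mathbb Z,\quad h\in\overline K(u).\]
Then $(w,z_C)$ is a chart along the complement $C^\circ$ in $C$ of $\sigma$ and the nodes, and $(w,1/z_C)$ is a chart at $C\cap\sigma$. If $C'$ meets $C$ and is further from $\sigma$, we can choose $h$ such that $z_C=wz_{C'}$. In this case $(z_C,1/z_{C'})$ is a chart at the node.

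For type (b) we blow up this node, and $\xi=wz_{C'}^2$ is a coordinate on $\Gamma$. For type (c) we further blow up a point $\xi=\gamma\neq0$ of $\Gamma$.

In these charts, $\dd u$ is a nowhere vanishing section of $\Omega^1_X(\log\Delta)(\Theta_0)$. It follows that $\Xi$ is the divisor of $\partial/\partial z$ as a section of $T_X(-\log\Delta)$. Reading this off gives the following local equations for $\Xi$:
\begin{equation}\label{localXi}
\begin{array}{ll}
w^\nu&\text{along }C^\circ,\\
(z-h)^{-1}&\text{at nodes and along $\sigma$ and $\Gamma$, away from }\Gamma^*,\\
(z-h)^{-1}e^{-1}&\text{along $\Gamma^*$, where $e$ is a local equation of }\Gamma^*.
\end{array}
\end{equation}

\begin{lemma}\label{nonzero}
None of the forms $\beta\cdot\Theta$, $\beta\cdot\Xi$ and, if $k=0$, $\beta\cdot G_t$ vanishes identically on $V_A$. For each $v\in S$, the form $\beta\cdot M$ on $V_A$ involves one of the coordinates $y_{i,v}$.
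\end{lemma}

\begin{proof}
Every vertical component of $\Delta$ has a nonzero coefficient in $\Theta$. At least one coordinate of $V_A$ belongs to such a component. If $k=0$, then $X_\infty$ is one of the $E_j$, and it occurs in the expansion of the class of $G_t$ in our basis.

Both $\Xi$ and \eqref{Mdec} have coefficient $1$ at $\sigma$. At a node of $D$, their local equations are $(z-h)^{-1}$ and $w^{\pm1}(z-h)^{-1}$. These are nonconstant monomials in the chart, because $w$ and $z-h$ are multiplicatively independent monomials.
\end{proof}

\subsection{Local conditions}
Changing the metric by a factor uniformly close to $1$ changes $H$ and $c$ by factors close to $1$. We may therefore assume that the metric is semialgebraic at archimedean places and locally constant at finite places.

Choose a finite set $S'\supset S$, containing the places above $2$, outside which the model, the metric, the special fibres and the charts all have good reduction. For each component $E$ of $\Delta$, choose local heights $\lambda_{E,v}\ge0$ such that $\exp\lambda_{E,v}$ is semialgebraic for $v\mid\infty$. At finite places take them from locally constant metrics, and for $v\notin S'$ take the intersection multiplicity times $\log q_v$. Extend $\lambda_{E,v}$ linearly in $E$.

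For $v\in S'$, partition $X(K_v)$ into finitely many pieces, each relatively compact in one chart. At archimedean places we take semialgebraic pieces. At finite places we take polydiscs, so small that the metrics are constant on them and that $\UU(\OO_v)$ is a union of pieces if $v\notin S$.

The \emph{local datum} of a point of $(X\setminus\Delta)(K_v)$ is defined as follows.
\begin{itemize}
\item For $v\in S'$, it consists of the piece containing the point and the values $\lambda_{E,v}$, rounded down to integers if $v\mid\infty$.
\item For $v\notin S'$, it consists of the intersection multiplicities with the components of $\Delta_{K_v}$.
\end{itemize}
Let $\Omega_v\subset K_v^2$ be the set of points with a given local datum, where for $v\notin S$ we only admit points of $\UU(\OO_v)$. The functions $\exp\lambda_{\Theta_0,v}$ and $\exp\lambda_{\Xi,v}$ are constant on $\Omega_v$, up to a bounded factor if $v\mid\infty$. Call their values $r_v$ and $s_v$. The \emph{slice} at $u$ is the set $\{z:(u,z)\in\Omega_v\}$, and $\mu_v(u)$ denotes its measure.

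\begin{lemma}\label{local}
The following hold uniformly in the local datum.
\begin{enumerate}
\item Let $v\in S'$. Then $u$ ranges in a ball of radius $O(r_v)$, and each slice lies in at most two balls of radius $O(s_v)$. If $v$ is finite, there is $\delta>0$ such that slices are unions of balls of radius $\delta s_v$ and $\mu_v$ is constant on balls of radius $\delta r_v$.
\item Let $v\notin S'$, and suppose that the datum does not involve $\Gamma^*$. Then $u$ ranges in a ball of radius $r_v$. A nonempty slice is a ball of radius $s_v$ with $O(1)$ balls of radius $s_v/q_v$ removed. The function $\mu_v/s_v$ is a combination, with bounded coefficients, of $O(1)$ indicator functions of subballs of the first ball. For the zero datum, $r_v=s_v=1$ and
\begin{equation}\label{zero}
\mu_v(u)=\mathbf 1_{\OO_v}(u)-\frac1{q_v}\sum_t a_{t,v}\mathbf 1_{|u-t|_v<1},
\end{equation}
where $t$ runs through the special points in $K_v$ and $0\le a_{t,v}\le2$.
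\item If $v\notin S'$ and the datum involves $\Gamma^*$, then $u$ ranges over $(q_v-1)/2$ balls of radius $r_v/q_v$. On these, each slice consists of two balls of radius $s_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the definition of $\Theta_0$, we have $|u-t|_v\ll r_v$ in a chart over $t\ne\infty$, and $|u|_v\asymp r_v$ in a chart over $\infty$. By \eqref{localXi}, $|z-h|_v\ll s_v$ away from $\Gamma^*$. Near $\Gamma^*$ we have $|\xi-\gamma|_v\ll|e|_v$, so $z$ is within $O(s_v)$ of one of the two roots of $\xi(u,z)=\gamma$.

Now let $v$ be finite. By \eqref{localXi}, moving $z$ by at most $\delta s_v$ multiplies the local equations of the components of $\Delta$ by $1+O(\delta)$ and moves any other chart coordinate by $O(\delta)$. So it preserves $\Omega_v$ for small $\delta$. The same is true if we move $u$ by at most $\delta r_v$ while holding fixed $z$ near $G_t$, $\xi$ near $\Gamma^*$, and $z_C$ elsewhere. The induced maps between slices are affine with unit slope, and hence preserve the measure.

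(2) For the zero datum, $\Omega_v$ is $\OO_v^2$ minus the residue discs of the points missing from $X\setminus\Delta$. There are at most two of these in each special fibre, which gives \eqref{zero}.

A nonzero datum belongs to a single fibre. Points reducing to $C^\circ$ have fixed $|w|_v$, and $z_C$ runs through $\OO_v$ minus the residue classes of the nodes. Points reducing to a node or to $\Gamma$ are described by conditions on $|z_C|_v$ and $|z_{C'}|_v$, so their slices are circles $|z-h|_v=s_v$. The datum fixes $|w|_v$ unless the reduction lies on $G_t$. In that case $w$ runs through the whole ball $|w|_v<r_v$. Thus $\mu_v$ is constant on the relevant circle and on the open ball inside it, and vanishes elsewhere.

(3) If the multiplicity is $a$, the conditions are $v(w)=2a$, $v(z_{C'})=-a$ and $v(wz_{C'}^2-\gamma)\ge a$. They are soluble exactly when $\gamma/w$ is a square, and then they define two balls of radius $s_v$.
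\end{proof}

A \emph{datum} $\bn$ is a collection of local data, almost all zero. Let $\Omega(\bn)=\prod_v\Omega_v\subset\Ad^2$, and let $\cA$ be the disjoint union of these sets. The rational points of $\cA$ are the points of $\UU(\OO_S)$ outside $\Delta$. For $P\in\cA$, define $\ell(P)=(\beta,y)\in\mathbb E$ by
\[\beta\cdot E=\sum_v\lambda_{E,v}(P)\quad(E\subset\Delta),\qquad y_{i,v}=\lambda_{D_i,v}(P),\]
using the rounded values. Thus $\ell$ depends only on the datum, and
\[\prod_vr_v\asymp e^{\beta\cdot\Theta_0},\qquad\prod_vs_v\asymp e^{\beta\cdot\Xi}.\]
We extend the height to $\cA$ by $H=\prod_v\|\dd u\wedge\dd z\|_v$. Its finite part depends only on the datum, and $\log H=\beta\cdot M+O(1)$.

Disjoint components of $D$ cannot both be close to a point of $X(K_v)$. Hence $\ell(P)$ lies at bounded distance from some $V_A$. For rational points, $\beta$ is the Weil height machine, so up to $O(1)$ it does not depend on our choices. The effective cone of $X_{\overline K}$ is generated by finitely many negative curves and base point free classes, whose heights are bounded below on $V$. Therefore
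\begin{equation}\label{near}
\operatorname{dist}\Bigl(\ell(P),\bigcup_AC_A\Bigr)\ll1\qquad\text{for }P\in\UU(\OO_S)\cap V(K).
\end{equation}

\section{Summations}\label{sums}

We keep the coordinates of Section~\ref{coordinates}. ``Definable'' refers to the o-minimal structure $\RR_{\mathrm{an},\exp}$. We use two known results.

First, the volumes of the members of a semialgebraic family of bounded sets form a definable function of the parameters \cite{CLR}.

Second, let $Z\subset\RR^l$ belong to a fixed definable family and lie in a Euclidean ball of radius $\varrho$. For a lattice $\Lambda$ with successive minima $\kappa_1\le\dots\le\kappa_l$, \cite[Theorem~1.3]{BW} gives
\begin{equation}\label{BW}
\#(Z\cap\Lambda)=\frac{\vol Z}{\det\Lambda}+O\Bigl(\sum_{0\le j<l}\frac{\varrho^j}{\kappa_1\cdots\kappa_j}\Bigr),
\end{equation}
with a constant that depends only on the family. Integrating over level sets gives the same estimate for bounded definable weights.

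\begin{lemma}\label{box}
Let $\mathcal B_v\subset K_v$ be balls, almost all equal to $\OO_v$, and let $R$ be the product of their radii. Let $g\colon K_\infty\to[-1,1]$ belong to a fixed definable family and be supported in $\prod_{v\mid\infty}\mathcal B_v$. For $G=g\cdot\prod_{v\nmid\infty}\mathbf 1_{\mathcal B_v}$ we have
\[\sum_{x\in K}G(x)=\int_{\Ad}G+O\bigl((1+R)^{1-1/d}\bigr).\]
In particular, $\prod_v\mathcal B_v$ contains $O(1+R)$ elements of $K$.
\end{lemma}

\begin{proof}
The group of idele classes of norm one is compact. So after an affine change of variables over $K$, the finite conditions define one of finitely many fractional ideals, and the support of $g$ lies in a Euclidean ball of radius $O(R^{1/d})$. Now apply \eqref{BW}.
\end{proof}

\subsection{An upper bound}
Divide $\mathbb E$ into unit cubes with respect to the coordinates $\beta\cdot E$ ($E\subset\Delta$) and $y_{i,v}$. We call them \emph{cells}. A point or a datum lies in a cell if its image under $\ell$ does. In estimates, $\beta$ refers to any point of the cell. We call $P$ \emph{$W$-close} if $\lambda_{E_j,v}(P)>W$ for some $j\in J$ and $v\in S'$.

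\begin{lemma}\label{upper}
Consider a cell on which $\beta\cdot\Theta$ and $\beta\cdot\Xi$ are bounded below by a fixed constant. The number of rational points of $\cA$ in the cell is $O(e^{\beta\cdot M})$. The number of those that are $W$-close is $O((e^{-W}+e^{-\beta\cdot\Theta})e^{\beta\cdot M})$. The same bounds hold for the volumes of the corresponding subsets of $\cA$.
\end{lemma}

\begin{proof}
The conjugate components of $E_j$ are disjoint. Hence the multiplicities along $E_j$ at the places outside $S'$ define an ideal of $K_j$, composed of primes of degree one over $K$. Its norm is $\asymp\exp(x_j-\sum_{v\in S'}\lambda_{E_j,v})$. Summing over the values at $S'$, we find $O(e^{x_j})$ possibilities for the part of the datum that belongs to $E_j$. Only $O(e^{x_j-W})$ of them have a value above $W$ at a place of $S'$. There are $O(1)$ possibilities for the pieces and for the part that belongs to $D$.

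By Lemma~\ref{local}, $\vol\Omega(\bn)\ll e^{\beta\cdot(\Theta_0+\Xi)}$. The volume bounds now follow from \eqref{Mdec}.

Let $k\ge1$, and fix a datum. Let $\kappa$ be the product of the $q_v$ over the places in case (3) of Lemma~\ref{local}. Then $\kappa\ll e^{\beta\cdot(\Theta_0-\Theta)}$. At each such place, the number of balls for $u$ times the number of balls for $z$ is less than $q_v$. By Lemma~\ref{box}, the datum contains
\[\ll\kappa\bigl(1+e^{\beta\cdot\Theta_0}/\kappa\bigr)\bigl(1+e^{\beta\cdot\Xi}\bigr)\ll e^{\beta\cdot(\Theta_0+\Xi)}\]
rational points. This proves both bounds.

Let $k=0$, and put $T=e^{\beta\cdot F}$ and $Q=e^{\beta\cdot(2F-\Theta)}$. Fix the part of the datum that does not belong to $X_\infty$. There are $O(Q)$ choices. Then $u\in\PP^1(K)$ has height $O(T)$ and lies in given balls for the chordal metrics, whose radii have product $O(1/Q)$. By the product formula, the chordal distances of two distinct points of height $O(T)$ have product $\gg T^{-2}$. Subdividing one archimedean ball, we see that there are
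\[O(1+T^2/Q)=O(e^{\beta\cdot\Theta})\]
values of $u$. Each of them leaves $O(1)$ choices for the rest of the datum and $O(e^{\beta\cdot\Xi})$ choices for $z$. As $M\sim2F+\Xi$, the first bound follows. The condition $\lambda_{X_\infty,v}>W$ shrinks one ball by a factor $O(e^{-W})$. Together with the first paragraph, this gives the second bound.
\end{proof}

\subsection{The first summation}
Fix $\varepsilon>0$. A cell is \emph{good} if it lies within distance $L/\varepsilon$ of the origin, if $\beta\cdot\Theta$ and $\beta\cdot\Xi$ are at least $\varepsilon L$, and, in the case $k=0$, if $\beta\cdot F$ and all $\beta\cdot G_t$ are at least $\varepsilon L$. Constants may now depend on $\varepsilon$. For $u\in\Ad$, put
\[G_\bn(u)=\vol\{z\in\Ad:(u,z)\in\Omega(\bn),\ H(u,z)\le B\}.\]

\begin{lemma}\label{first}
The number of points of $\cA\cap V(K)$ of height at most $B$ in a good cell is
\[\sum_{\bn}\sum_{u\in K}G_\bn(u)+O\bigl(e^{\beta\cdot M}B^{-\varepsilon/d+o(1)}\bigr),\]
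where $\bn$ runs through the data in the cell.
\end{lemma}

\begin{proof}
By the proof of Lemma~\ref{upper}, there are $O(e^{\beta\cdot(M-\Xi)})$ relevant pairs $(\bn,u)$. The same proof shows that the finitely many special values of $u$ contribute $O(e^{\beta\cdot M}B^{-\varepsilon})$.

Any other $u$ has height $B^{O(1)}$. So there are only $O(L/\log L)$ places at which the datum is nonzero or $u$ is congruent to a special value. By Lemma~\ref{local}, the indicator function of the set of admissible $z$ is therefore a signed sum of $B^{o(1)}$ functions as in Lemma~\ref{box}, with $R\ll e^{\beta\cdot\Xi}$. The number of $z\in K$ is thus $G_\bn(u)+O(B^{o(1)}e^{(1-1/d)\beta\cdot\Xi})$. The horizontal negative curves remove only $O(1)$ of them.
\end{proof}

\subsection{The remaining summation}
If $k=0$, we sum over the numerator and the denominator of $u$ at the same time. Let $\fb(u)$ be the denominator ideal of $u\in\Ad$, and let $\omega(\fm)$ be the number of prime factors of an ideal $\fm$.

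\begin{lemma}\label{farey}
Let $\fm\subset\OO_K$ be a nonzero ideal and $a\in\OO_K$. Let $T,R\ge1$ satisfy $T^2/\N\fm\ll R$, and let $\sqrt R\le Y\le R$. Suppose that every nonzero $(x_0,x_1)\in\OO_K^2$ with $x_1\equiv ax_0\bmod\fm$ has length at least $(T/Y)^{1/d}$ in $K_\infty^2$.

Let $g(u,x)$ belong to a fixed definable family of functions bounded by $1$, supported where $u\in K_\infty$ is bounded and $0<x\ll T$. Put $G(u)=g(u_\infty,\N\fb(u))$ if $u_v\in a+\fm\OO_v$ for all $v\mid\fm$, and $G(u)=0$ otherwise. Then
\[\sum_{u\in K}G(u)-\int_{\Ad}G\ll2^{\omega(\fm)}R\bigl((Y/R)^{1/d}+T^{-1/d}\bigr)\log(2RT).\]
\end{lemma}

\begin{proof}
Write $\fb(u)=x_0\fa^{-1}$ and $u=x_1/x_0$. Here $\fa$ runs through integral representatives of the class group, and $x_0$ lies in the usual fundamental domain for the units. This domain is definable, and all conjugates of a point in it have comparable size. So $(x_0,x_1)$ lies in a ball of radius $O(T^{1/d})$.

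M\"obius inversion expresses the sum through sums over the lattices
\[\Lambda_\fd=\{(x_0,x_1):x_0\in\fa\fd,\ x_1-ax_0\in\fa\fm\fd_2\},\]
where $\fd=\fd_1\fd_2$ is squarefree, $\fd_1\mid\fm$, and $\fd_2$ is coprime to $\fm$. The same inversion expresses $\int G$, with the sum over $x_1$ replaced by an integral divided by the covolume of $\fa\fm\fd_2$. We compare both with the expression in which both variables are integrated.

Since $\Lambda_\fd$ is an $\OO_K$-module, its minima satisfy $\kappa_1\asymp\kappa_d$ and $\kappa_{d+1}\asymp\kappa_{2d}$. Put $p=T/\kappa_1^d$ and $p'=T/\kappa_{2d}^d$. Minkowski's second theorem gives $pp'\ll R/\N\fd_2^2$. Multiplying a shortest vector by a shortest element of $\fd_2^{-1}$ and using the hypothesis gives $p\ll Y/\N\fd_2$. The error in \eqref{BW} is therefore
\[\ll1+p+p^{1/d}(pp')^{1-1/d}\ll1+R^{1-1/d}Y^{1/d}/\N\fd_2.\]
We sum this over $\N\fd_2\ll Y$. For larger $\fd_2$ there are no lattice points in the support, and the integrals add up to $O(R/Y)=O(Y)$ for each $\fd_1$. This is acceptable.

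In the expression for $\int G$, substitute $x_1=ux_0$ and apply \eqref{BW} to the sum over $x_0$ for each fixed $u$. The error for $\fd$ is
\[\ll\frac{T}{\N\fm\,\N\fd_2}\min\bigl\{(T/\N\fd)^{1-1/d},\,T/\N\fd\bigr\}.\]
The sum over $\fd$ is $O(2^{\omega(\fm)}RT^{-1/d}\log2T)$.
\end{proof}

\begin{prop}\label{countvol}
Uniformly over the good cells, the number of points of $\cA\cap V(K)$ of height at most $B$ in the cell is
\[\vol\{P\in\cA\text{ in the cell}:H(P)\le B\}+o(e^{\beta\cdot M}).\]
\end{prop}

\begin{proof}
By Lemma~\ref{first}, we have to replace $\sum_uG_\bn(u)$ by $\int G_\bn$. The function $G_\bn$ is $\prod_{v\nmid\infty}\mu_v$ times an archimedean volume. That volume is a definable function of $u_\infty$ and the parameters, of size $O(\prod_{v\mid\infty}s_v)$.

Expand the finite factors by Lemma~\ref{local}. The places in $S'$ and those with a nonzero datum give $\kappa B^{o(1)}$ terms, with $\kappa$ as in the proof of Lemma~\ref{upper}. The factors \eqref{zero} give a further sum over squarefree ideals $\fd$, with $O(1)^{\omega(\fd)}$ residue classes of weight $1/\N\fd$. For large $C$, the terms with $\N\fd>B^C$ vanish at the nonspecial $u\in K$ and contribute negligibly to the integral. The remaining weights add up to $B^{o(1)}$. Special values of $u$ are negligible as before.

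If $k\ge1$, apply Lemma~\ref{box} to each term. The error for $\bn$ is
\[\ll B^{o(1)}e^{\beta\cdot\Xi}\,\kappa\,\bigl(e^{\beta\cdot\Theta_0}/\kappa\bigr)^{1-1/d}\ll B^{-\varepsilon/d+o(1)}e^{\beta\cdot(\Theta_0+\Xi)}.\]
Summing over $\bn$ proves the claim.

Let $k=0$. By Lemma~\ref{upper}, we may discard the $W$-close data, provided that we let $W$ tend to infinity at the end. Then $u_v$ lies in a fixed compact set and $r_v\asymp1$ for $v\in S'$. After scaling $u$ by an $S'$-unit, we may assume that $u_v\in\OO_v$ for the finite $v\in S'$.

Let $T$ and $Q$ be as in the proof of Lemma~\ref{upper}, and put
\[R=T^2/Q\ge B^\varepsilon,\qquad Y=RB^{-\varepsilon/4}.\]
Fix the datum except for the multiplicities along $X_\infty$ outside $S'$. There are $O(Q)$ such choices. Outside $S'$, each imposes a congruence $u\equiv a\bmod\fm$ with $\N\fm\asymp Q$. The omitted multiplicities are those of $\fb(u)$. They affect the cell, the height and the measures of the slices only through $\N\fb(u)$.

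Sum $G_\bn$ over these multiplicities and expand as above. We obtain functions as in Lemma~\ref{farey}, with total weight $B^{o(1)}e^{\beta\cdot\Xi}$. Their congruences refine $u\equiv a\bmod\fm$ and have moduli of norm $B^{O(1)}$. If $(a,\fm)$ satisfies the hypothesis of that lemma, so do these refinements. The error is then $O(e^{\beta\cdot\Xi}RB^{-\varepsilon/(4d)+o(1)})$, which is acceptable because $QRe^{\beta\cdot\Xi}=e^{\beta\cdot M}$.

Every other choice contributes $O(Re^{\beta\cdot\Xi})$ to the sum and to the integral, by the proof of Lemma~\ref{upper}. It remains to show that there are $o(Q)$ of them. Each comes with a nonzero $(x_0,x_1)$ of length less than $(QB^{\varepsilon/4}/T)^{1/d}$ such that $x_1\equiv ax_0\bmod\fm$.

Suppose that $x_1=tx_0$ for a special $t$. Then $x_0\ne0$ is divisible by the part of $\fm$ that comes from the other fibres. That part has norm $\asymp Qe^{\beta\cdot G_t}/T\ge QB^\varepsilon/T$, which is impossible for large $B$.

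Hence $\fm$ divides the nonzero $S'$-integer $\prod_t(x_1-tx_0)$, where $t$ runs through the geometric special points. By the divisor bound, $(x_0,x_1)$ belongs to at most $B^{o(1)}$ choices. The number of such vectors is $O(Q^2B^{\varepsilon/2}/T^2)=O(QB^{-\varepsilon/2})$, as required.
\end{proof}

\section{The leading constant}\label{constant}

The \emph{chamber} attached to our coordinates and to $A$ is the open subset of $\mathbb E$ on which the forms
\begin{equation}\label{forms}
\beta\cdot\Theta,\quad\beta\cdot\Xi,\quad x_j\ (j\in J),\quad y_{i,v}\ (i\in A_v),\quad\beta\cdot G_t\ (\text{if }k=0)
\end{equation}
are positive.

\begin{prop}\label{chamber}
Let $f$ be a continuous function with compact support in a chamber. Then
\[\sum_{\substack{P\in\UU(\OO_S)\cap V(K)\\H(P)\le B}}f\Bigl(\frac{\ell(P)}L\Bigr)=\Bigl(\tau_\fin\tau_A\int_{V_A^1}f+o(1)\Bigr)BL^{b-1}.\]
Moreover, $\tau_\fin\tau_A>0$, and the intersection of the chamber with $V_A^1$ lies in $C_A$.
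\end{prop}

\begin{proof}
Only good cells at bounded distance from $V_A$ contribute. If $k=0$, points on $X_\infty$ have $\beta\cdot F=O(1)$ and do not contribute. The sum of $e^{\beta\cdot M}$ over the contributing cells is $O(BL^{b-1})$. By Lemma~\ref{upper}, Proposition~\ref{countvol} and the uniform continuity of $f$, we may replace the sum by the corresponding integral over $\cA$.

Let $\tau=\prod_v\tau_v$ on $\cA$. Since $\dd u\,\dd z=|\disc K|^{-1}H\,\dd\tau$, this integral is
\begin{equation}\label{integral}
\frac B{|\disc K|}\int_\cA\phi(\log H-L)\,f(\ell/L)\,\dd\tau,\qquad\phi(x)=e^x\mathbf 1_{x\le0}.
\end{equation}
Note that $\int_\RR\phi=1$. We may regard $f$ as a function of the coordinates of $V_A$.

First consider the places outside $S$. For $v\notin S'$, let $a_j(v)$ be the number of primes of $K_j$ of degree one above $v$. Every residue disc of $\UU(\OO_v)$ has $\tau_v$-measure $q_v^{-2}$. Hence, uniformly for $s_j\ge0$,
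\[\int_{\UU(\OO_v)}\exp\Bigl(-\sum_js_j\lambda_{E_j,v}\Bigr)\dd\tau_v=1+\sum_ja_j(v)q_v^{-1-s_j}+O(q_v^{-2}).\]
The product over $v\notin S$ is therefore $\prod_j\zeta_{K_j}(1+s_j)$ times a positive function that is continuous at $s=0$. As $s\to0$, it is asymptotic to $|\disc K|\tau_\fin/\prod_js_j$. In particular, $\tau_\fin>0$. By the continuity theorem for Laplace transforms, the image of $L^{-\rho}\prod_{v\notin S}\tau_v$ under $(L^{-1}\sum_{v\notin S}\lambda_{E_j,v})_j$ converges vaguely to $|\disc K|\tau_\fin$ times Lebesgue measure on $\RR_{\ge0}^J$.

Now let $v\in S$. On the support of the integrand, $P_v$ tends to $D_{A_v}$ as $B\to\infty$. There $\tau_v$ is asymptotic to the product of the measure on $D_{A_v}(K_v)$ and the measures $\dd a_i/|a_i|_v$, where the $a_i$ are local equations of the $D_i$, $i\in A_v$. Under $-\log|a_i|_v$, the measure $\dd a_i/|a_i|_v$ gives a long interval a mass asymptotic to $c_v$ times its length. For archimedean $v$, its image is exactly $c_v$ times Lebesgue measure.

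So the image of $L^{-\#A_v}\tau_v$ under $(y_{i,v}/L)_{i\in A_v}$ converges on the open orthant to $\tau_{A_v}$ times Lebesgue measure. We have $\tau_{A_v}>0$, because $D_{A_v}$ is a rational point or $\sigma\cong\PP^1$. Also $\lambda_{E_j,v}/L\to0$ in measure, because $E_j$ meets $D_{A_v}$ in a null set.

Finally, fix an archimedean place $v_0$ and integrate over it first. Near $D_{A_{v_0}}$ and away from the $E_j$, the contribution of $v_0$ to $\log H$ is a linear form in the $-\log|a_i|_{v_0}$ plus a continuous function. By Lemma~\ref{nonzero}, this form is nonzero, so we can use it as a variable of integration. Dominated convergence shows that the inner integral is
\[L^{\#A_{v_0}-1}\bigl(\tau_{A_{v_0}}f_1+o(1)\bigr),\]
uniformly in the other places. Here $f_1$ is the integral of $f$ over the variables $y_{i,v_0}$ subject to $\beta\cdot M=1$. It is a continuous function with compact support in the remaining coordinates. Inserting the two limits above into \eqref{integral} gives the formula.

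If $f\ge0$ is supported away from $C_A$, the sum vanishes for large $B$ by \eqref{near}. Then $f$ vanishes on $V_A^1$, which proves the last assertion.
\end{proof}

\begin{lemma}\label{positive}
If a pair has a ruling, then $c>0$ and $N(B)\gg BL^{b-1}$ for large $B$.
\end{lemma}

\begin{proof}
For all $v$, take $A_v=\{\sigma\}$ if $k=0$, and the face at $\sigma\cap X_\infty$ otherwise. Start with all coordinates of $V_A$ equal to $1$. Make a coordinate belonging to $X_\infty$ large. Then $\beta\cdot\Theta>0$, and $\beta\cdot G_t>0$ if $k=0$. Next make a coordinate belonging to $\sigma$ large, so that also $\beta\cdot\Xi>0$.

This point lies in the chamber, and it has $\beta\cdot M>0$ by \eqref{Mdec}. So the chamber meets $V_A^1$, and both claims follow from Proposition~\ref{chamber}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Let $(\beta,y)\in C_A$. By hypothesis, one of the given rulings has $\beta\cdot\Xi\ge0$. In each of its special non-boundary fibres, choose $G_t$ such that $\beta\cdot G_t$ is maximal. If $X_t$ has $r$ components, then
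\[\beta\cdot(X_t-G_t)\le\Bigl(1-\frac1r\Bigr)\deg(t)\,\beta\cdot F\le\frac{r-1}2\deg(t)\,\beta\cdot F.\]
For a twisted fibre we have $\beta\cdot\Gamma^*\le\beta\cdot F/2$. For $k\le1$, admissibility now gives
\[\beta\cdot\Theta\ge\Bigl(2-k-\frac{n+m}2\Bigr)\beta\cdot F\ge0.\]
For $k=2$ we have $n=m=0$, and $\Theta$ is equivalent to the chosen component of the second boundary fibre. So again $\beta\cdot\Theta\ge0$.

We have thus found finitely many systems of coordinates such that, at each point of $C_A$, all the forms \eqref{forms} of one system are nonnegative. By \eqref{near} and Lemma~\ref{upper}, every unit ball in $\mathbb E$ contains $\ell(P)$ for only $O(e^{\beta\cdot M})$ points $P\in\UU(\OO_S)\cap V(K)$. When $k=0$, we apply the lemma with two choices of $X_\infty$ in order to cover all points of $V$.

By Lemma~\ref{nonzero}, the forms \eqref{forms} of these systems define finitely many hyperplanes in $V_A$, which we call walls. Summing the last bound shows that the points of height at most $B$ for which $\ell(P)$ is within $O(1)$ of $C_A$ and within $2\varepsilon L$ of one of its walls number $O((\varepsilon+o(1))BL^{b-1})$.

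Let $\mathcal K$ be the union over $A$ of the points of $C_A$ with $\beta\cdot M\le1$ that have distance at least $\varepsilon$ from the walls of $V_A$. This set is compact and is covered by chambers. Choose a subordinate partition of unity on a neighbourhood of $\mathcal K$, and apply Proposition~\ref{chamber} to its members. This gives
\[N(B)=\Bigl(\tau_\fin\sum_A\tau_A\alpha_A+O(\varepsilon)+o(1)\Bigr)BL^{b-1}.\]
Letting $\varepsilon\to0$ proves \eqref{formula}, and $c>0$ by Lemma~\ref{positive}.
\end{proof}

\section{Counting in log degree one}\label{one}

\begin{proof}[Proof of Theorem~\ref{lower}]
By Theorem~\ref{main}, we may assume that $M^2=1$. Then $|M|$ defines a birational morphism $X\to\PP^2$, and $D_0$ is a conic, possibly reducible. Our assumptions on $U$ exclude $X=\PP^2$. As $X$ is split, a rational point is blown up. The lines through it form a ruling, and Lemma~\ref{positive} applies.
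\end{proof}

\begin{example}
Theorem~\ref{criterion} applies to the pairs of log degree one counted in \cite{Ort,DW,BDOW}.

For the boundary $D_2$ in \cite{Ort}, with the notation of that paper, the rulings $l_0-l_1$ and $l_0-l_2$ have $(n,m,k)=(0,0,2)$ and $(1,0,1)$. Their classes \eqref{Xi} are $E_8-E_5$ and $E_7-E_5$, whose sum is equivalent to $E_1+2E_2+E_3$.

For the surface of type $\mathbf A_1+\mathbf A_3$ minus any of its three lines, with the notation of \cite[\S2.1]{BDOW}, the ruling $l_0-l_1$ has $(n,m,k)=(0,0,2)$. Its class $\Xi=l_0-l_4-l_5$ is effective.
\end{example}

The counterexample has a ruling with two boundary fibres and one more reducible fibre. The density of integral points on the fibre over a unit $\eta$ is then governed by the number of divisors of $\eta-1$. That this number can be abnormally large is well known for $2^n-1$; see \cite{KL}.

\begin{proof}[Proof of Theorem~\ref{counter}]
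In $\PP^2$, with coordinates $(x:y:z)$, blow up $(0:0:1)$, the infinitely near point in the direction $x=y$, and the points $(1:0:0)$, $(0:1:0)$ and $(0:1:1)$. This gives a split weak del Pezzo surface $X$. Its $(-2)$-curves are the strict transforms of the first exceptional curve and of $x=0$. The anticanonical sections
\[x^2y,\quad xy^2,\quad xyz,\quad x^2z,\quad z(x-y)(z-y)\]
map $X$ onto \eqref{quartic}.

The preimage $D$ of the removed line consists of the two $(-2)$-curves and the strict transform of $y=0$. In the standard basis, their classes are
\[l_1-l_2,\qquad l_0-l_1-l_4-l_5,\qquad l_0-l_1-l_3.\]
They are part of a basis of $\Pic X$, and $M=l_0$. So $(X,D)$ is a pair of log degree one, and $H$ is log-anticanonical.

Since $\#S\ge2$, there is an $S$-unit $\theta\in\OO_K$ that is not a root of unity. Put $\eta=\theta^n$. For coprime $a,z\in\OO_K$ with $a\mid\eta-1$, consider
\[P=\Bigl(a\eta:a:z:\eta z:\frac{z(z-a)(\eta-1)}{a\eta}\Bigr).\]
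This point satisfies \eqref{quartic}. Its coordinates lie in $\OO_S$, and the first three generate the unit ideal. Hence $P\in\UU(\OO_S)$. The ideal $(a)$ is the denominator of $x_2/x_1$, so different ideals give different points.

By Schinzel's theorem \cite{Sch}, for all large $j$ some prime ideal divides $\theta^j-1$ but no $\theta^i-1$ with $0<i<j$. So $\eta-1$ has at least $\tau(n)-O(1)$ prime factors, where $\tau(n)$ is the number of divisors of $n$. Let $h_K$ be the class number. By grouping prime factors of one ideal class into products of $h_K$, we find $\gg2^{\tau(n)/h_K^2}$ principal ideals $(a)$ dividing $\eta-1$.

Let $n\le\delta_1\log B$ with $\delta_1$ small. For each such ideal, choose a generator $a$ whose conjugates have comparable size. Then all conjugates of $a$ and $a\eta$ have modulus at most $B^{1/(2d)}$. Every $z$ whose conjugates have modulus at most $B^{1/d}$ gives $H(P)\le B$. By M\"obius inversion, the number of these $z$ that are coprime to $a$ is
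\[\gg B\prod_{\mathfrak p\mid a}\Bigl(1-\frac1{\N\mathfrak p}\Bigr)\gg\frac B{\log\log B}.\]

All these points come from the line $x=\eta y$. For large $n$, only $O(1)$ of them lie outside $V'$. We have found $\gg2^{\tau(n)/h_K^2}B/\log\log B$ points. Finally, let $n$ be the largest product of initial primes below $\delta_1\log B$. Then $\log\tau(n)\gg\log\log B/\log\log\log B$, and the theorem follows.
\end{proof}

For the points used in this proof, $x_0/x_1$ is an $S$-unit, so it lies in one of finitely many square classes. This is why they form a thin set. We do not know whether \eqref{formula} holds for \eqref{quartic} after a suitable thin set is removed.

\end{document}
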